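\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\rt}{rt}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Cerny}{\v{C}ern\'y}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\title{Extremal One-Cluster Automata and the\\
Hybrid \Cerny--Road Coloring Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Zhu proved that a synchronizing one-cluster automaton with $n$ states, cycle
length $m$ and level $\ell$ has reset threshold at most
$(m-1)(n-1)+m\ell\le(n-1)^2$. We strengthen this theorem in two ways. First,
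for $n\ge6$ the value $(n-1)^2$ is attained only by the \Cerny\ automaton.
Second, synchronization need not be assumed: a one-cluster automaton of rank
$r$ has a word of rank $r$ and length at most
\[
 (m-r)(n-1)+(m-r+1)\ell\le(n-r)(n-1).
\]
Using the non-synchronizing case, we then prove the hybrid \Cerny--road
coloring conjecture: every primitive digraph with $n$ vertices and constant
out-degree has a coloring with reset threshold at most $n^2-3n+3$. This bound
is sharp for every $n\ge3$. The only linear algebra needed is a short
determinant identity; the remaining arguments are combinatorial.
\end{abstract}

\section{Introduction}

A word that sends all states of a complete deterministic automaton $A$ to the
same state is a \emph{reset word}. If one exists, $A$ is \emph{synchronizing},
and the length of a shortest one is the \emph{reset threshold} $\rt(A)$. The
\Cerny\ conjecture predicts $\rt(A)\le(n-1)^2$ for automata with $n$ states.
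Equality holds for the \Cerny\ automaton $\mathcal C_n$~\cite{Cerny}. Its state
set is $\Z_n$, one letter acts by $x\mapsto x+1$, and the other sends $0$ to $1$
and fixes the remaining states. The known general upper bounds are cubic; see
\cite{Volkov} and, for a recent one, \cite{Cubic}.

An automaton is \emph{one-cluster} if the functional digraph of some letter has
a single cycle, and \emph{circular} if that cycle contains every state. The
conjecture was proved by Dubuc for circular automata~\cite{Dubuc}, by Steinberg
for one-cluster automata with a cycle of prime length~\cite{Steinberg}, and by
Zhu for all one-cluster automata~\cite{Zhu}. Zhu's estimate is
\begin{equation}\label{eq:zhu}
 \rt(A)\le(m-1)(n-1)+m\ell\le(n-1)^2,
\end{equation}
where $m$ is the length of the cycle and $\ell$ is the largest distance to it
along that letter. This paper addresses three questions that \eqref{eq:zhu}
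leaves open.

The first is when $(n-1)^2$ is attained. Computations suggest that, apart from
sporadic examples with at most six states, $\mathcal C_n$ is the only extremal
automaton~\cite{Trahtman06,BDZ}. Don and Zantema showed that for $n\ge5$ no
nontrivial letter can be added to $\mathcal C_n$ without lowering its reset
threshold~\cite{DZ}. We prove uniqueness within the one-cluster class, over any
alphabet. To our knowledge this is new even for circular automata.

The second is what happens without synchronization. The \emph{rank} of a word
is the size of its image, and the rank of an automaton is the least rank of a
word. Words of minimum rank were studied for one-cluster automata by Carpi and
D'Alessandro~\cite{CD}, and for circular automata by Kari, Ryzhikov and
Varonka~\cite{KRV}. We give a bound for every rank that reduces to
\eqref{eq:zhu} at rank one.

The third is what remains true when no one-cluster letter is given, but we may
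choose the labels of the edges. By Trahtman's road coloring
theorem~\cite{Trahtman09}, every primitive digraph of constant out-degree has a
synchronizing coloring. Volkov's \emph{hybrid \Cerny--road coloring problem}
asks how short a reset word can be arranged. Ananichev, Gusev and Volkov
conjectured that $n^2-3n+3$ letters always suffice~\cite{AGV10}; see also
\cite{AGV13}. Quadratic bounds were known in special cases, including digraphs
with a Hamiltonian path~\cite{CD} and digraphs with a proper cycle of prime
length~\cite{Steinberg}. We know of no earlier subcubic bound for all primitive
digraphs. We prove the conjectured bound.

All three results rest on the relative extension property conjectured by
Kisielewicz, Kowalski and Szyku\l a~\cite{KKS} and proved in~\cite{Zhu}. We
obtain it from Cramer's rule, in place of Zhu's spectral analysis. For
colorings we follow the stability method of Culik, Karhum\"aki and
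Kari~\cite{CKK}, with Trahtman's criterion for a stable pair. Carpi and
D'Alessandro combined stability with one-cluster estimates in the presence of a
Hamiltonian path. The main new point here is that Trahtman's criterion can be
met by a \emph{one-cluster} letter in every primitive digraph, unless two
vertices can be identified at once.

Section~\ref{sec:main} fixes notation and states the results.
Section~\ref{sec:det} proves the extension property, Section~\ref{sec:rank}
the rank bound, and Section~\ref{sec:eq} the equality case.
Sections~\ref{sec:tall} and~\ref{sec:hybrid} treat colorings.
Section~\ref{sec:remarks} discusses sharpness and what is left open.

\section{Automata, colorings, and the main results}\label{sec:main}

Let $A$ have state set $Q$ and alphabet $\Sigma$, with $n=|Q|$. Words act on the
right. For $S\subseteq Q$ we write $Sw$ for the image and $Sw^{-1}$ for the full
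preimage. The matrix $P_w$ has entry $1$ in position $(q,qw)$ for each $q$ and
zeros elsewhere, and $[S]$ is the characteristic row of $S$.

Suppose $a$ is a one-cluster letter with cycle $C$. The \emph{level} of a state
$q$ is the least $j$ with $qa^j\in C$, and $\ell$ is the largest level. Put
\[
 m=|C|,\qquad t=n-m,\qquad\text{so that }\ell\le t.
\]
The slack in the second inequality of \eqref{eq:zhu} is
\begin{equation}\label{eq:slack}
 (n-1)^2-\bigl((m-1)(n-1)+m\ell\bigr)=m(t-\ell)+t(t-1).
\end{equation}
Letters other than $a$ are \emph{controls}. A word $w$ \emph{extends}
$S\subseteq C$ if $|C\cap Sw^{-1}|>|S|$.

Digraphs may have loops and multiple edges, and always have constant
out-degree. A digraph is \emph{primitive} if it is strongly connected and its
cycle lengths have greatest common divisor $1$. A \emph{coloring} labels the
edges leaving each vertex bijectively by a fixed alphabet, and so defines an
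automaton.

The first statement is our tool. For synchronizing automata it is due to Dubuc
when $\ell=0$ and to Zhu when $\ell\ge1$, and the form below is implicit in
Zhu's argument. The three theorems after it are the results of the paper.

\begin{theorem}[Short relative extension]\label{thm:ext}
Let $A$ be one-cluster and $S\subseteq C$. If $|C\cap S(ua^\ell)^{-1}|\ne|S|$
for some word $u$, then $wa^\ell$ extends $S$ for some word $w$ with
$|w|\le n$.
\end{theorem}

\begin{theorem}[Arbitrary rank]\label{thm:rank}
A one-cluster automaton of rank $r$ has a word of rank $r$ and length at most
\[
 (m-r)(n-1)+(m-r+1)\ell\le(n-r)(n-1).
\]
\end{theorem}

\begin{theorem}[Equality case]\label{thm:eq}
Let $A$ be a synchronizing one-cluster automaton with $n\ge6$ states. Then
$\rt(A)<(n-1)^2$, unless $A$ becomes isomorphic to $\mathcal C_n$ when identity
letters and repeated copies of letters are deleted.
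\end{theorem}

\begin{theorem}[Hybrid \Cerny--road coloring]\label{thm:hybrid}
Every primitive digraph with $n$ vertices has a synchronizing coloring with
reset threshold at most $n^2-3n+3$.
\end{theorem}

\begin{example}[Running example]\label{ex:run}
Let $Q=\Z_4\cup\{p\}$, with $xa=x+1$ on $\Z_4$ and $pa=0$. Let $b$ agree with
$a$ except that $3b=p$. This is a coloring of the Wielandt digraph on five
vertices. For the letter $a$ we have $m=4$ and $t=\ell=1$.
\end{example}

\section{The determinant identity and short relative extension}\label{sec:det}

Fix $S\subseteq C$, put $T=P_a$, and define
\[
 F(w)=|C\cap S(wa^\ell)^{-1}|-|S|=[C]P_w\gamma,
 \qquad \gamma=T^\ell[S]^{\mathsf T}-\tfrac{|S|}{m}[Q]^{\mathsf T}.
\]
Since $[C]T=[C]$ and $T^{\ell+m}=T^\ell$, we have
\begin{equation}\label{eq:F}
 F(\varepsilon)=0,\qquad F(aw)=F(w)=F(wa^m).
\end{equation}
The following standard observation shortens words on which $F$ is nonzero.

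\begin{lemma}[Independent prefixes]\label{lem:prefix}
Suppose that $F(w)\ne0$ and that $F$ vanishes on every word obtained from $w$
by deleting a nonempty factor. Then the $|w|+1$ rows $[C]P_u$, with $u$ a
prefix of $w$, are linearly independent.
\end{lemma}

\begin{proof}
Write $w=u_iv_i$ with $|u_i|=i$. The matrix with entries
$F(u_iv_j)=([C]P_{u_i})(P_{v_j}\gamma)$ is triangular, and each diagonal entry
is $F(w)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ext}]
Let $k$ be the least number of controls in a word on which $F$ is nonzero. By
\eqref{eq:F}, $k\ge1$. Let $w$ be a shortest word with $k$ controls and
$F(w)\ne0$. It begins with a control, and $|w|\le n-1$ by
Lemma~\ref{lem:prefix}.

Put $B=\sum_{g\ne a}P_g$. Marking $a$ by $x$ and controls by $y$, Cramer's rule
gives the identity of formal power series
\[
 \sum_u F(u)\,x^{|u|_a}y^{|u|-|u|_a}
 =[C](I-xT-yB)^{-1}\gamma=\frac{N(x,y)}{\det(I-xT-yB)},
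\]
where $N$ is a polynomial of total degree at most $n-1$. The left side is
divisible by $y^k$. Let $\sum_jc_jx^j$ be its coefficient of $y^k$, with $c_j=0$
for $j<0$. Since $a$ has a single cycle, $\det(I-xT)=1-x^m$. Hence
$(1-x^m)\sum_jc_jx^j$ is the coefficient of $y^k$ in $N$, and has degree at most
$n-1-k$. In particular
\[
 c_{n-k}-c_{n-k-m}=0.
\]
Deleting initial letters $a$ and using \eqref{eq:F}, we see that $c_j$ is the
sum of $F(u)$ over the words $u$ that begin with a control, have $k$ controls,
and have length at most $j+k$. Therefore
\begin{equation}\label{eq:window}
 \sum_u F(u)=0,
\end{equation}
where $u$ runs over the words that begin with a control, have $k$ controls, and
satisfy $n-m<|u|\le n$. One of these words has the form $wa^{mi}$, and its term
is nonzero. So some term is positive.
\end{proof}

\paragraph{The running example: the vanishing sum.}
For $S=\{0\}$ we have $k=1$. The words in \eqref{eq:window} are
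$ba,ba^2,ba^3,ba^4$, and the values of $F$ are $0,0,-1,1$.

\medskip
The first extension is cheaper than the later ones. The next lemma is the
singleton start of \cite{Steinberg,Zhu}.

\begin{lemma}[Singleton start]\label{lem:start}
If some word merges two states of $C$, then $ua^\ell$ does so for some $u$ with
$|u|\le t+1$.
\end{lemma}

\begin{proof}
Take $u$ shortest such that $ua^\ell$ sends two states of $C$ to one state $q$,
and let $S=\{q\}$. For every shorter word $u'$, the word $u'a^\ell$ permutes
$C$, so $F(u')=0$ and $[C]P_{u'}T^\ell=[C]$. By Lemma~\ref{lem:prefix}, the rows
of the $|u|$ proper prefixes of $u$ are independent. They lie in the preimage
under $T^\ell$ of the line spanned by $[C]$. This preimage has dimension $t+1$,
because $T^\ell$ has rank $m$.
\end{proof}

\section{Full fibres and words of minimum rank}\label{sec:rank}

Let $A$ be one-cluster of rank $r$, and put $\mu=m/r$. The \emph{fibre} of a
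word $w$ over a state $q$ is $C\cap\{q\}w^{-1}$. It is \emph{full} if it has
$\mu$ elements. Full fibres play the role of the sets of maximal weight in
\cite{Friedman,CD}. The next lemma shows how quickly one can be produced.

\begin{lemma}[Full fibres]\label{lem:fibre}
\begin{enumerate}
\item[(i)] The largest size of a fibre is $\mu$.
\item[(ii)] If $\mu\ge2$, some word $v$ ending in $a^\ell$ has a full fibre and
satisfies $|v|\le t+1+\ell+(\mu-2)(n+\ell)$.
\item[(iii)] If $S$ is a full fibre, then $|C\cap S(ua^\ell)^{-1}|=\mu$ for every
word $u$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $K\subseteq C$ be an image of $Q$ of size $r$. Every word is injective on
each of the sets $Ka^j$, $0\le j<m$, and these cover each state of $C$ exactly
$r$ times. So a fibre has at most $m/r$ elements. A word of rank $r$ covers $C$
by at most $r$ fibres, which proves (i).

If $S$ is the fibre of $w$ over $q$, then $C\cap S(ua^\ell)^{-1}$ is the fibre
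of $ua^\ell w$ over $q$. Thus no word $ua^\ell$ extends a full fibre, and
Theorem~\ref{thm:ext} gives (iii). Now suppose $0<|S|<\mu$. Take a word $z$ with
a full fibre over some state $p$, and choose $j$ with $pa^{j+\ell}\in S$. Then
$za^ja^\ell$ extends $S$. By Theorem~\ref{thm:ext}, we can enlarge the fibre $S$
by prepending at most $n+\ell$ letters. Starting from Lemma~\ref{lem:start} and
doing this at most $\mu-2$ times proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
If $\mu=1$, take $a^\ell$. Otherwise let $v$ be as in
Lemma~\ref{lem:fibre}(ii), with a full fibre over $q\in C$, and put $w_1=v$.

Suppose $w_j$ has full fibres over $j<r$ distinct states. Their union has
$j\mu<m$ elements, so it misses $qa^i$ for some $i\le j\mu$. Put
$w_{j+1}=va^iw_j$. By Lemma~\ref{lem:fibre}(iii), this word has full fibres over
the same $j$ states. It also has one over the new state $qa^iw_j$.

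The $r$ full fibres of $w_r$ cover $C$, so $a^\ell w_r$ has rank $r$. Its length
is at most
\begin{equation}\label{eq:rank}
 \ell+r|v|+\mu\binom r2\le(m-r)(n-1)+(m-r+1)\ell-\frac{m(r-1)}2.
\end{equation}
The second inequality of the theorem amounts to $(m-r+1)\ell\le t(n-1)$. This is
trivial for $t=0$, and otherwise follows from $\ell\le t$ and $m\le n-1$.
\end{proof}

\section{Critical sets and the equality case}\label{sec:eq}

In this section we prove Theorem~\ref{thm:eq}. Assume $n\ge6$ and
$\rt(A)=(n-1)^2$. By \eqref{eq:slack} and the case $r=1$ of
Theorem~\ref{thm:rank}, either $t=\ell=0$ or $t=\ell=1$. In both cases $m\ge5$
and
\begin{equation}\label{eq:tight}
 \rt(A)=\ell+(m-2)(n+\ell)+(t+1+\ell).
\end{equation}

For nonempty $S\subseteq C$, let $D(S)$ be the least length of a word mapping
$C$ into $S$. A reset word followed by a suitable power of $a$ extends every
nonempty proper subset of $C$. So Theorem~\ref{thm:ext} gives
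\begin{equation}\label{eq:D}
 D(S)\le(m-|S|)(n+\ell).
\end{equation}
Call $S$ \emph{critical} if $2\le|S|<m$ and equality holds in \eqref{eq:D}. We
have $D(S)\le|w|+D(C\cap Sw^{-1})$ whenever the last set is nonempty. Also
$\rt(A)\le\ell+D(S)+|w|$ whenever $w$ maps $S$ to a single state. Together with
\eqref{eq:tight}, these inequalities give two rules.
\begin{enumerate}
\item[(K1)] A word $w$ that extends a critical set $S$ has length at least
$n+\ell$. If $|w|=n+\ell$, then $C\cap Sw^{-1}$ has $|S|+1$ elements, and it is
critical or equal to $C$.
\item[(K2)] A word that merges two states of $C$ has length at least $t+1+\ell$.
If its length is $t+1+\ell$, its fibre containing these states is a critical
pair.
\end{enumerate}
By Lemma~\ref{lem:start} and Theorem~\ref{thm:ext}, there are therefore critical
sets of every size from $2$ to $m-1$.

\subsection{The circular case}

Let $Q=C=\Z_n$ and $xa=x+1$. Call a letter \emph{singular} if it is not a
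permutation. Since $A$ is synchronizing, there is such a letter.

\step{Singular letters.}
Let $Q\setminus\{p\}$ be critical. If a letter $f$ has $p-j$ outside its image,
with $0\le j<n$, then $fa^j$ extends $Q\setminus\{p\}$. By (K1), $j=n-1$. Thus
every singular letter misses exactly one state, namely $p+1$. Shift the labels
so that this state is $0$.

Fix a singular letter $f$, and let $\delta\ne0$ be the state with two preimages.
Then
\[
 |S(fa^j)^{-1}|-|S|=1_S(\delta+j)-1_S(j).
\]
Call $y\in S$ an \emph{entry} of $S$ if $y-\delta\notin S$. An entry $\delta+j$
with $0\le j<n$ makes $fa^j$ an extending word. So a critical set has no entry
other than $\delta-1$.

We also record a restriction on an arbitrary letter $z$, with states read as the
integers $0,\dots,n-1$:
\begin{equation}\label{eq:hess}
 \text{if $x$ is the only preimage of $xz$, then }xz\le x+1.
\end{equation}
Indeed, the image of $fa^xza^{n-1-xz}$ misses $-1$. This word therefore extends
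the critical set $Q\setminus\{-1\}$, and has length at least $n$.

\step{The element $\delta$ generates $\Z_n$.}
Suppose that $H=\langle\delta\rangle$ has index $\nu\ge2$. A critical set $S$ of
size $|H|$ has at most one entry, so it is a coset of $H$. Fix a letter $z$. The
sets $Z_i=S(za^i)^{-1}$, $0\le i<\nu$, partition $Q$. By (K1) none has more than
$|H|$ elements, so each has exactly $|H|$.

If $\delta+j$ is an entry of $Z_i$, with $0\le j<n$, then $fa^jza^i$ extends
$S$. Hence $n-1-\nu\le j\le n-1$. A coset that meets two of the sets $Z_i$
contains an entry of each. Among $\nu+1$ consecutive residues only the first and
last lie in a common coset, so at most one coset is split in this way. Each of
the other cosets is then some $Z_i$, and consequently so is the last one. Thus
every letter permutes the cosets, contradicting synchronization.

\step{The letter $f$ is the \Cerny\ letter.}
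It follows that the only critical set of size $k$ is
$X_k=\{\delta-1,2\delta-1,\dots,k\delta-1\}$; put $X_n=Q$. By (K2),
$\{\delta\}f^{-1}=X_2$. By (K1) applied to $fa^{n-1}$, we have
$(X_k+1)f^{-1}=X_{k+1}$ for $2\le k<n$. Hence
\[
 (\delta-1)f=\delta,\qquad xf=x+1-\delta\quad(x\ne\delta-1).
\]
Suppose $2\le\delta\le n-1$. Choose $x\in\{0,\dots,\delta-2\}$ with
$x\not\equiv2\delta-1$; for $\delta=2$ the choice $x=0$ works. Then $x$ is the
only preimage of $xf=x+1-\delta+n\ge x+2$, contrary to \eqref{eq:hess}. So
$\delta=1$. Thus every singular letter sends $0$ to $1$ and fixes the other
states, and $X_k=\{0,\dots,k-1\}$.

\step{Permutation letters.}
This step is also covered by \cite{DZ}; we include a direct proof. Let $z$ be a
permutation other than the identity. By \eqref{eq:hess}, its cycles have the
form $(i,i+1,\dots,j)$ with $0\le i\le j<n$. It is not the transposition
$(0,1)$, since then $fza$ would extend $X_2$. So $yz=y+1$ for some
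$1\le y\le n-2$.

Let $y'z=y+2$, so that $Z=X_2(za^{n-1-y})^{-1}=\{y,y'\}$. Suppose $y'=y-1$. For
$y=1$ this contradicts \eqref{eq:hess}. For $y\ge2$, the word
$fa^{y-2}za^{n-1-y}$ has length $n-1$ and extends $X_2$, contradicting (K1).
Hence $y$ is an entry of $Z$. The word $fa^{y-1}za^{n-1-y}$ has length $n$ and
extends $X_2$ to $\{0,1,y'-y+1\}$. By (K1) this set is $X_3$, so $y'=y+1$.

Thus $(y+1)z=y+2$, and repeating the argument gives $(n-1)z=0$. The form of the
cycles now forces $z=a$. So $A$ is as described in Theorem~\ref{thm:eq}.

\subsection{One off-cycle state}

We show that the case $t=\ell=1$ does not occur. Let $C=\Z_m$ with $xa=x+1$, and
let the off-cycle state $s$ satisfy $sa=0a=1$. Here $n+\ell=m+2$.

By (K2), no word of length at most two merges two states of $C$. In particular
$za$ permutes $C$ for every letter $z$. By Lemma~\ref{lem:start}, some word $fga$
merges two states of $C$. Then $Cf\ne C$, so $Cf=Q\setminus\{0\}$.

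The letter $g$ is injective on $Q\setminus\{0\}$, and the image of this set
contains both $0$ and $s$. As $Cg$ does not contain both, one of them is $sg$
and the other lies in $(C\setminus\{0\})g$. Since $ga$ permutes $C$, the state
$h=0g$ lies in $C\setminus\{0\}$, and $g$ is a permutation of $Q$. Put $v=fg$.
Then $Cv=Q\setminus\{h\}$, so
\[
 |C\cap S(va^j)^{-1}|-|S|=1_S(j)-1_S(j+h)\qquad(S\subseteq C,\ j\ge1).
\]
In this subsection, call $y\in S$ an \emph{entry} if $y+h\notin S$. An entry
$y\in\{1,\dots,m\}$ makes $va^y$ an extending word. So a critical set has no
entry other than $0$. In particular, the critical set of size $m-1$ is
$C\setminus\{h\}$.

\step{The case $sg=s$.}
Now $g$ permutes $C$. With $1\le h<m$, the word $va^{m-h}g$ maps $C$ onto
$C\setminus\{h\}$. By (K1), $h=1$. The critical sets are therefore
$X_k=\{0,-1,\dots,1-k\}$.

An entry $y\in\{1,\dots,m\}$ of $X_kg^{-1}$ makes $va^yg$ extend $X_k$, so
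$y\ge m-1$. Also $0\notin X_kg^{-1}$. Hence $X_kg^{-1}=X_k-1$ for $2\le k<m$,
and so $xg=x+1$ for all $x\in C\setminus\{-1,-2\}$. The $g$-cycle through $0$
thus has length at least $m-1\ge4$.

Define distinct states $x_0,\dots,x_3\in C$ by $x_0f=s$ and $x_kfg^k=0$ for
$k=1,2,3$. The word $fg^ka$ merges $x_0$ with $x_k$, and
$\{x_0,x_1\}=\{0,-1\}$ by (K2). For some $k\in\{2,3\}$ we have
$x_k\notin\{0,-1,-2\}$. This state is an entry of $\{x_0,x_k\}$, so that pair is
extended by a word of length at most $m-1$. By \eqref{eq:D},
\[
 \rt(A)\le1+(m-3)(m+2)+(m-1)+5=m^2-1,
\]
which contradicts $\rt(A)=m^2$.

\step{The case $sg=0$.}
Now $Cg=Q\setminus\{0\}$, so we may take $f=g$ and $v=g^2$. Define $y,y'\in C$ by
$yg=s$ and $y'g=y$. The word $va$ merges $S=\{y,y'\}$, so $S$ is critical. As
$y\ne0$, it is not an entry, and $y'=y+h$. If $y'\ne0$, then likewise $y=y'+h$;
if $y'=0$, then $y=h$. In both cases $h=m/2$, and $S$ is a coset of $\{0,h\}$.

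We have $Cg^3=Q\setminus\{hg\}$ and $hg\notin\{0,h\}$. If $hg\ne s$, then $g^3a^j$
extends $S$ for the $j\in\{1,\dots,h\}$ that lies in $S$, contrary to (K1).
Hence $hg=s$, and $S=\{0,h\}$.

Partition $Q$ into the $h$ cosets of $S$, with $s$ added to $S$. Fix a letter
$z$. The pairs $Z_i=C\cap S(za^i)^{-1}$, $1\le i\le h$, partition $C$. If some
coset is not one of these pairs, then at least two cosets are not. In that case
some $j\in\{1,\dots,h-1\}$ is an entry of some $Z_i$. The word $va^jza^i$ has
length at most $m+2$ and extends $S$ to a three-element set containing
$\{0,h\}$. The third element is a nonzero entry of that set, contrary to (K1).
So the pairs $Z_i$ are exactly the cosets.

Finally, $sz$ and $0z$ lie in the same class. Otherwise, as
$Cg=Q\setminus\{0\}$, the word $gza^i$ would extend $S$ for the
$i\in\{1,\dots,h\}$ with $sza^i\in S$. Thus every letter permutes the $h\ge3$
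classes, contradicting synchronization. This completes the proof of
Theorem~\ref{thm:eq}.\qed

\section{Stable pairs and tall unicycles}\label{sec:tall}

We turn to colorings. A pair of states $p,q$ is \emph{stable} if for every word
$u$ some word merges $pu$ and $qu$. Stability is a congruence, and it has a
single class exactly when the automaton is synchronizing~\cite{CKK}. The
following is the recoloring step of \cite{CKK}, with lengths recorded.

\begin{lemma}[Lifting]\label{lem:lift}
Let $A$ be a coloring of a primitive digraph $G$. Let $\theta$ be a congruence of
$A$ such that each class is mapped to a single state by some word of length at
most $\lambda$. Then the digraph $G'$ of $A/\theta$ is primitive, and each
synchronizing coloring $A'$ of $G'$ yields a coloring of $G$ with reset
threshold at most $\rt(A')+\lambda$.
\end{lemma}

\begin{proof}
Walks in $G$ project to walks in $G'$, so $G'$ is primitive. The coloring $A'$
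arises from $A/\theta$ by permuting the letters separately at each class. Apply
the same permutation at every state of that class. In the resulting coloring of
$G$, a reset word of $A'$ maps $Q$ into one class. Starting from a single class,
any word of $A$ can be imitated letter by letter.
\end{proof}

A \emph{unicycle} of $G$ is a choice of one outgoing edge at each vertex that
creates exactly one cycle. Its edges can be labelled $a$ in some coloring, so we
use the notation $C,m,t,\ell$ for it. The \emph{root} of an off-cycle vertex is
the first cycle vertex that it reaches. The unicycle is \emph{tall} if
$\ell\ge1$ and all vertices of level $\ell$ have the same root.

\begin{lemma}[Trahtman \cite{Trahtman09}]\label{lem:traht}
If the $a$-edges of a strongly connected automaton form a tall unicycle, then
two distinct states form a stable pair.
\end{lemma}

\begin{proof}
By strong connectivity, some image $K$ of $Q$ of minimum size contains a state
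of level $\ell$. It contains only one, because $a^\ell$ merges all such states.
So $Ka^{\ell-1}$ and $Ka^{\ell-1+m}$ are images of minimum size that differ in
exactly one element. For any word $u$ and any word $w$ of minimum rank, $uw$
maps both sets bijectively onto $Qw$. Hence $uw$ merges the two elements in
which they differ.
\end{proof}

A vertex is a \emph{bunch} if all its outgoing edges have the same head. Two
distinct bunches with the same head are \emph{twins}. Trahtman's construction
of a letter with a unique highest tree allows that letter many cycles. We need
it to have only one.

\begin{proposition}[Tall unicycles]\label{prop:tall}
A primitive digraph with at least two vertices and no twin bunches has a tall
unicycle.
\end{proposition}

\begin{proof}
Suppose it has none. For a cycle $C$, let $d(C)$ be the largest distance from a
vertex to $C$. An \emph{approach} to $C$ of length $h\ge1$ is a path
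$p_1\to\dots\to p_h\to\rho$ with $\rho\in C$ and distinct $p_i\notin C$. Let
$R_\rho$ be the set of initial vertices of approaches ending at $\rho$. We claim:
\begin{itemize}
\item[$(*)$] A tall unicycle with cycle $C$ and level at least $h$ exists if some
approach of length $h$ ends at $\rho$ and every vertex outside $C\cup R_\rho$ is
at distance less than $h$ from $C$.
\end{itemize}
To see this, extend the approach to a tree on $R_\rho\cup\{\rho\}$ directed
towards $\rho$, and let the other off-cycle vertices follow shortest paths to
$C$. These paths never enter $R_\rho$. Note that $(*)$ holds in every strongly
connected digraph.

By $(*)$ and our assumption, no approach to a cycle $C$ is longer than $d(C)$.
Let $L$ be the maximum of $d(C)$. Then $L\ge1$, since otherwise all cycles would
have length $n\ge2$. Choose $C$ longest among the cycles with $d(C)=L$.

Every cycle $Z$ meets $C$. Otherwise, each vertex at distance $L$ from $C$
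reaches $Z$ in at most $L$ steps, and hence without meeting $C$. All these
vertices then lie in a common $R_\rho$, and $(*)$ applies.

Let $p_1\to\dots\to p_L\to\rho$ be any approach to $C$ of length $L$, and let $x$
be an in-neighbour of $p_1$. No cycle avoids $C$ and no approach is longer than
$L$. Hence $x$ and all out-neighbours of $p_L$ lie on $C$. Let $C'$ be the cycle
obtained from $C$ by replacing the $\sigma$ vertices strictly between $x$ and
$\rho$ with $p_1,\dots,p_L$.

If $d(C')<L$, every vertex at distance $L$ from $C$ reaches some $p_i$ without
meeting $C$, and $(*)$ applies. So $d(C')=L$. If $\sigma\ge1$, the replaced
vertices form an approach to $C'$, so $\sigma\le L$ in any case. The choice of
$C$ gives $|C|+L-\sigma=|C'|\le|C|$. Thus $\sigma=L$.

In particular $\rho$ is determined by $x$. Any out-neighbour of $p_L$ could have
served as $\rho$, so $p_L$ is a bunch with head $\rho$. But $C'$ is also longest
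among the cycles with $d(C')=L$, and the replaced vertices form an approach to
it of length $L$. By the same argument, the last of them is a bunch with head
$\rho$. These two bunches are twins, a contradiction.
\end{proof}

\section{Reset accounting and proof of the hybrid conjecture}\label{sec:hybrid}

Put $\beta(n)=n^2-3n+3=(n-1)^2-(n-2)$. We first show that, in a smallest
counterexample, every tall unicycle has a single short tail. This restricts the
edges enough to save the last $n-2$ letters.

\begin{proof}[Proof of Theorem~\ref{thm:hybrid}]
The case $n=1$ is trivial. For $n=2$ there is a loop, and a single letter can be
made a reset word. Let $G$ be a counterexample with $n\ge3$ minimal. Note that
$\beta(n)-\beta(n-1)=2n-4$.

\step{Twin bunches.}
Identifying twin bunches is a congruence of any coloring, and
Lemma~\ref{lem:lift} applies with $\lambda=1$. Since $\beta(n-1)+1\le\beta(n)$,
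there are no twin bunches. By Proposition~\ref{prop:tall}, $G$ has a tall
unicycle.

\step{Tall unicycles give synchronizing colorings.}
Let the $a$-edges of a coloring form a tall unicycle, and suppose its rank is
$r\ge2$. By Lemma~\ref{lem:traht}, its stability congruence has $n'$ classes with
$2\le n'<n$.

If $n'>n/2$, some class is a singleton. Every class can be mapped into it by a
word of length at most $n'-1$. Lemma~\ref{lem:lift} gives a coloring with reset
threshold at most $\beta(n-1)+n-2\le\beta(n)$, a contradiction.

If $n'\le n/2$, then $n\ge4$. Let $v$ be the word of Lemma~\ref{lem:fibre}(ii),
or the empty word if $\mu=1$, and let $M$ be a full fibre of $v$. Since
$\mu\le m/2$, $\ell\le t$ and $m(n+t)\le n^2$, in both cases
\[
 |v|\le n^2/2-2n+1.
\]
If $p\in M$ and $p'\in C$ form a stable pair, then $p'\in M$. Otherwise a word
$w$ merging $pv$ and $p'v$ would give $vw$ a fibre larger than $M$. For each
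stability class $B$, some $Ba^{\ell+i}$ with $0\le i<m$ meets $M$, and is
therefore contained in $M$. So Lemma~\ref{lem:lift} applies with
$\lambda=n-1+|v|$. It gives reset threshold at most
\[
 \beta(n/2)+n^2/2-n=\tfrac34n^2-\tfrac52n+3\le\beta(n),
\]
again a contradiction. Hence every such coloring is synchronizing.

\step{Tall unicycles are lollipops.}
By Theorem~\ref{thm:rank} and \eqref{eq:slack}, every tall unicycle satisfies
\[
 m(t-\ell)+t(t-1)<n-2=m+t-2.
\]
If $1\le\ell<t$, the left side is at least $m+t$. So $\ell=t$, which means that
the off-cycle vertices form a single path. Call a unicycle with $\ell=t\ge1$ a
\emph{lollipop}; every lollipop is tall. The inequality now reads
$(t-1)^2<m-1$, and in particular $t<m$.

From now on fix a lollipop with $t$ as large as possible. Then:
\begin{itemize}
\item[$(\dagger)$] No tall unicycle has more than $t$ off-cycle vertices.
\end{itemize}
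Label its cycle by $\Z_m$, with edges $x\to x+1$, and its tail by
$p_1\to\dots\to p_t\to0$. To \emph{switch} to an edge is to substitute it for the
chosen edge with the same source.

\step{Choice of the lollipop.}
No cycle $Z$ of $G$ lies within the tail. Otherwise, go once around $C$ and then
follow a shortest path from $C$ to $Z$, ending at $\rho$, say. This is an
approach to $Z$ of length at least $m$. A vertex outside $Z\cup R_\rho$ lies in
the tail and meets $Z$ while descending it, so its distance from $Z$ is less than
$t<m$. Then $(*)$, applied to $Z$, contradicts $(\dagger)$.

Consequently $p_1$ has an in-neighbour on $C$. Write it as $-\sigma-1$ with
$0\le\sigma<m$. If $\sigma\ge1$, switching to this edge gives a lollipop with tail
$-\sigma,\dots,-1$. So $\sigma\le t$.

We may assume $\sigma<t$. Indeed, if $\sigma=t$, the two lollipops play symmetric
roles. The last vertices of their tails, $p_t$ and $-1$, both have an edge to
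$0$, so they are not both bunches. Say $p_t$ has an edge to $y\ne0$. Then
$y\in C$, since the tail contains no cycle. Switching to $p_t\to y$ keeps the
cycle and the tail, moves the root, and changes $\sigma$. The new value is again
at most $t$, hence less than $t$.

Color the lollipop by $a$, the edge $-\sigma-1\to p_1$ by $b$, and the remaining
edges arbitrarily. This coloring $A$ is synchronizing. We show that
$\rt(A)\le\beta(n)$.

\step{The edges leaving cycle vertices.}
Let $W=\{-t-1,\dots,-1\}\subseteq C$. A \emph{chord} is an edge $x\to y$ with
$x,y\in C$ and $y\ne x+1$. Switching to a chord produces more than $t$ off-cycle
vertices, so by $(\dagger)$ the result is not tall. The skipped arc and the tail
must therefore have different roots and equal heights. Thus:
\begin{enumerate}
\item[(a)] Every chord has the form $x\to x+t+1$ with $x\notin W$.
\end{enumerate}
Switching to an edge $-j-1\to p_i$, where $0\le j<m$, leaves two off-cycle paths,
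possibly empty. They have $j$ and $i-1<t$ vertices and different roots. If
$j\ge t$, the result is tall, so $j+i-1\le t$. Thus:
\begin{enumerate}
\item[(b)] Every edge from $C$ to the tail starts in $W$. If it starts at $-t-1$,
it ends at $p_1$.
\end{enumerate}
We need one more restriction.
\begin{enumerate}
\item[(c)] If $G$ has a chord, every edge from $C$ to the tail is $-1\to p_1$ or
$-t-1\to p_1$.
\end{enumerate}
To prove (c), switch to a chord and let $E$ be the arc of $t$ vertices that it
skips. Then switch also to an edge $-j-1\to p_i$ with $j<t$. If $-j-1\in E$, the
tree with root $0$ has height at least $t$, and the rest of $E$ has height less
than $t$. This is a tall unicycle with $2t$ off-cycle vertices, contrary to
$(\dagger)$. If $-j-1\notin E$, then $E$ and its root avoid $-j,\dots,-1$, because
the chord starts outside $W$. Now $E$ is the unique highest tree, and there are
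$t+j+i-1$ off-cycle vertices. By $(\dagger)$, $j=0$ and $i=1$. Together with (b),
this proves (c).

\step{Cheap initial extensions.}
Define $\varphi\colon C\to C$ by $xba^t=\varphi(x)+t$. Thus $\varphi(x)=xb$ if
$xb\in C$, and $\varphi(x)=i-t-1$ if $xb=p_i$. By (a) and (b),
\[
 \varphi(W)\subseteq\{-t,\dots,0\},\qquad
 \varphi(-t-1)=\varphi(-\sigma-1)=-t.
\]
In particular $ba^t$ merges two states of $C$. Put $K=\lceil m/t\rceil\ge2$. We
claim that some word of length at most
\begin{equation}\label{eq:cheap}
 t+1+(K-2)n
\end{equation}
sends at least $K$ states of $C$ to a single state.

Suppose first that $G$ has no chord, so that $\varphi(x)=x+1$ outside $W$. Let
$S\subseteq C$ with $1\le|S|<m/t$. Some element of $S$ is followed on the cycle by
$t$ non-elements. So some translate $S'$ of $S$ meets $\{-t,\dots,0\}$ in exactly
$\{-t\}$, and then $|\varphi^{-1}(S')|>|S|$. Hence $ba^{t+j}$ extends $S$ for some
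$0\le j<m$. This word has length at most $n$. Starting from $ba^t$, at most $K-2$
such extensions prove the claim.

Suppose next that $G$ has a chord. By (c), $\sigma=0$. By (a) and (c),
$\varphi(x)\in\{x+1,x+t+1\}$ for every $x\ne-1$. For $0\le k<K$, the set
$J_k=\{-1,-1-t,\dots,-1-kt\}$ has $k+1$ elements. For $k\ge1$ we have
$\varphi(J_k)\subseteq\{-t,-2t,\dots,-kt\}$. As $xba^{n-1}=\varphi(x)+t-1$, the
word $ba^{n-1}$ maps $J_k$ into $J_{k-1}$. Therefore $(ba^{n-1})^{K-2}ba^t$ sends
$J_{K-1}$ to a single state. This proves the claim in the second case.

\step{The total length.}
By Theorem~\ref{thm:ext}, at most $m-K$ further extensions reach $C$, each of
length at most $n+t$. Prepending $a^t$ then gives a reset word. By
\eqref{eq:cheap} and $Kt\ge m$,
\begin{align*}
 \rt(A)&\le2t+1+(K-2)n+(m-K)(n+t)\\
 &\le2t+1+(m-2)n+m(t-1)\\
 &=\beta(n)-(t-1)(t-2)\le\beta(n).
\end{align*}
This contradicts the choice of $G$.
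\end{proof}

\paragraph{The running example: the complete word.}
In Example~\ref{ex:run} we have $\sigma=0$ and $K=4$, and there is no chord. The
construction gives
\[
 Q\xrightarrow{\,a\,}C\xrightarrow{\,ba^4\,}\{1,2,3\}
 \xrightarrow{\,ba^4\,}\{2,3\}\xrightarrow{\,ba\,}\{0\},
\]
a reset word of length $13=\beta(5)$.

\section{Sharpness and remaining questions}\label{sec:remarks}

Theorem~\ref{thm:hybrid} is sharp for every $n\ge3$. The Wielandt digraph is an
$n$-cycle with one additional edge that skips one vertex. With its edges
repeated to make the out-degree two, it has a unique coloring up to isomorphism
and renaming of letters, and that coloring has reset threshold
$n^2-3n+3$~\cite[Theorem~2]{AGV13}. Colorings in \cite{AGV13} may put several
labels on one edge of a digraph with unequal out-degrees.
Theorem~\ref{thm:hybrid} covers that setting too, since edges can be repeated to
equalize the out-degrees. We have not determined all the extremal digraphs.

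Theorem~\ref{thm:eq} identifies the extremal one-cluster automata, but not the
next largest reset threshold. The experiments reported in
\cite{Trahtman06,AGV13} suggest that it is $n^2-3n+4$ for large $n$. Our proof
uses exact equality at every extension step and does not give this gap.

Theorem~\ref{thm:rank} falls short of the rank conjecture, which predicts a word
of length at most $(n-r)^2$~\cite{KRV}. For $m>r$, the right side of
\eqref{eq:rank} is at most $(n-r)^2+(r-1)(m-2r)/2$. The excess comes from the
rotations between successive copies of $v$, and we have not been able to remove
it. Finally, none of these results settles the \Cerny\ conjecture for automata
without a one-cluster letter.

\end{document}
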